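# The Richardson shape is not a polytope, and competing species coexist, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kordzakhia and Lalley proved that two species can coexist in their competition model on $\mathbb Z^d$, assuming that the limit shape of the Richardson model is uniformly curved. We remove the assumption, for every $d\ge2$ and any number of species. The main step is a quantitative theorem that distinct maximal faces of the limit shape never meet. It implies that exponential first-passage percolation has a non-polytopal limit shape and uncountably many geodesic rays in every dimension $d\ge2$. In the plane, we also deduce the Kordzakhia–Lalley shape conjecture from the recently announced strict convexity of the limit shape.

## 1. Introduction

In the *competition model* of Kordzakhia and Lalley [KL], each site of $\mathbb Z^d$ is empty or holds one coloured particle. Initially finitely many sites are occupied. Each particle sends a copy of itself to each neighbouring site at rate 1, replacing whatever is there. Throughout, $d\ge2$.

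The occupied set $Z(t)$ is the Richardson model. Equivalently, it is a ball of first-passage percolation with independent mean-one exponential edge weights. Write $T(x,y)$ for the passage time, $\mu$ for the limiting norm, and $S=\{\mu\le1\}$ for the limit shape.

### Previous results

**Competition.** Kordzakhia and Lalley proved that two colours both survive with positive probability *if $S$ is uniformly curved*. They conjectured that the region of each colour, divided by $t$, converges almost surely [KL, Conjecture 1]. Coletti and de Lima [CL] proved coexistence on random geometric graphs, where the shape is a Euclidean ball. When particles cannot be displaced, coexistence on $\mathbb Z^d$ is known unconditionally [HP, GM, H1]. Those proofs use that first-passage times determine the colours, which fails here.

**The shape.** Non-polygonal planar shapes were obtained for certain weight laws with atoms [DH, AD]. The cube and the cross-polytope were excluded in high dimension [AT]. A 2026 preprint of OpenAI [O] states that for $d=2$ the shape $S$ is strictly convex and $C^1$. That statement does not give uniform curvature. (An improvement of [O], which I have not seen, is mentioned in [JRS].) For $d\ge3$ I know of no earlier proof that $S$ is not a polytope.

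**Geodesics.** Under a curvature assumption, Newman [N] showed that all geodesic rays have directions and that all directions occur. Hoffman [H2] obtained four rays in the plane unconditionally. The existence of infinitely many rays is among the questions of [ADH].

### New results

For $x,y\ne0$ put $\hat x=x/\mu(x)$ and
$$\Delta(x,y)=2-\mu(\hat x+\hat y).$$
Thus $\Delta(x,y)=0$ exactly when the segment $[\hat x,\hat y]$ lies in $\partial S$. A *maximal face* is a maximal convex subset of $\partial S$.

**Theorem 1 (shape).** There are $\alpha\in(0,1]$ and $C<\infty$, depending only on $d$, such that
$$\Delta(x,z)\le C\big(\Delta(x,y)+\Delta(y,z)\big)^\alpha\qquad\text{for all }x,y,z\neq0 .$$
The maximal faces of $S$ are pairwise disjoint, and there are uncountably many. In particular, $S$ has uncountably many extreme points and is not a polytope.

**Theorem 2 (geodesics).** Almost surely, every geodesic ray from the origin has all its limiting directions in a single maximal face, and every maximal face occurs in this way. In particular, there are uncountably many geodesic rays from the origin.

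**Theorem 3 (coexistence).** Start the competition model from any finite configuration with $k\ge2$ colours. There are nonempty open cones $\mathcal C_1,\dots,\mathcal C_k$ such that the following has positive probability: for all large $t$ and all $i$, every occupied $x\in\mathcal C_i$ with $\mu(x)\ge t^{3/4}$ has colour $i$ at time $t$. On this event every colour keeps a positive fraction of the population.

**Theorem 4 (planar shape conjecture).** Let $d=2$ and suppose that $S$ is strictly convex, as stated in [O]. Let $\mathcal R(t)$ be the set of sites of a given colour. Almost surely, either the colour dies out or $\mathcal R(t)/t$ converges in Hausdorff distance to
$$\{0\}\cup\{au:\ 0\le a\le1,\ u\in\Theta\}$$
for a random closed set $\Theta\subset\partial S$. The limits of the different colours cover $S$.

Theorems 1–3 do not depend on [O]. I do not prove strict convexity, differentiability or the shape conjecture for $d\ge3$. I also do not prove that $\Theta$ is a finite union of arcs, as [KL] expect.

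### Method

Suppose that two flat pieces of $\partial S$ meet at an angle. Travel along either piece is almost free relative to its supporting functional, so a path can search many parallel slabs for a shortcut. Shortcuts must therefore be unlikely. A counting argument then shows that travel in the common direction is too slow. This is also the outline of the planar differentiability proof in [O], and the counting goes back to Kesten and Alexander.

For $d\ge3$ the angle confines a path in only one transverse direction. The planar change of measure and planar grids are then unavailable. We replace the former by an insertion inequality (Section 3). We replace the latter by cells defined through the random metric, and control these by volume doubling and Ruzsa's triangle inequality.

## 2. Tools

Constants $c,C>0$ depend only on $d$ unless stated otherwise. We write $[x]$ for a lattice point nearest to $x$, and $S^*=\{p: p\cdot x\le\mu(x)\text{ for all }x\}$. For a lattice path $\gamma$, let $\tau(\gamma)$ be the sum of its weights, counted with multiplicity. Its *displacement* is its last vertex minus its first.

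### Concentration

Kesten [K] proved
$$P\big(|T(0,x)-ET(0,x)|\ge u\sqrt{\mu(x)}\big)\le Ce^{-cu}\qquad(u\le c\mu(x)).$$
Alexander [Al] proved $0\le ET(0,x)-\mu(x)\le C\sqrt{\mu(x)}\log(2+\mu(x))$. Hence
$$P\big(|T(0,x)-\mu(x)|>r^{2/3}\big)\le C\exp(-cr^{1/6})\qquad(r\ge1,\ \mu(x)\le10r).\tag{1}$$
For $\mu(x)\le\sqrt r$, one instead bounds $T$ by the weight of a fixed path.

Let $\pi=P(T(0,x)>\mu(x)-1)$, where $\mu(x)\le r$. By (1) and Cauchy–Schwarz,
$$0\le ET(0,x)-\mu(x)\le-(1-\pi)+r^{2/3}\pi+o(1)\qquad(r\to\infty).$$
So for large $r$,
$$P\big(T(0,x)>\mu(x)-1\big)\ge\tfrac14r^{-2/3}\qquad(\mu(x)\le r).\tag{2}$$

### Counting

Consider a countable family of events $E_b$ of the form "some path has property $b$". We assume that each property depends only on $\gamma$ and $\tau(\gamma)$, and persists when $\tau(\gamma)$ decreases. A path with property $b$ *witnesses* $E_b$.

**Lemma 5.** Let $\Gamma\ge1$ and suppose $P(E_b)\le(4\Gamma)^{-4}$ for all $b$. For each $k$, fix a set of at most $\Gamma^k$ sequences $(b_1,\dots,b_k)$. Almost surely, for all large $k$, none of these sequences has $k/4$ or more indices $i$ whose events $E_{b_i}$ have edge-disjoint witnesses.

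*Proof.* By the van den Berg–Kesten inequality ([BK]; see [AGH] for continuous variables), the probability of disjoint occurrence is at most the product of the probabilities. The bad event for $k$ therefore has probability at most $\Gamma^k2^k(4\Gamma)^{-k}=2^{-k}$. Apply Borel–Cantelli. ∎

### Arrows

Put an independent rate-one Poisson process of arrows on each directed edge. A *space-time path* moves forward in time and may jump along arrows. Write $(x,s)\to(y,t)$ if such a path joins these two points.

Let $T_\Lambda$ be the passage time using only paths in $\Lambda\subset\mathbb Z^d$. By the memoryless property,
$$P(T_\Lambda(x,y)\le t)=P\big((x,0)\to(y,t)\text{ inside }\Lambda\big).$$
In particular, $F_z(t)=P(T(0,z)\le t)$ satisfies
$$F_{z+z'}(t+t')\ge F_z(t)F_{z'}(t').\tag{3}$$

## 3. The insertion inequality

The next lemma says that a long confined path can take many unlikely shortcuts, provided that each one leads into a disjoint copy of the confining set.

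**Lemma 6.** Let $0,x\in\Lambda$, and let $\zeta\in\mathbb Z^d$ satisfy $\Lambda\cap(\Lambda+\zeta)=\emptyset$. Suppose $\eta=F_\zeta(L)>0$. If $k\ge2$ and $N\ge1$ are integers and $t\ge kNL$, then
$$P\big(T(0,x+k\zeta)>t+kL\big)\le4P\big(T_\Lambda(0,x)>t\big)+\frac{16k^3}{N\eta}.$$

*Proof.* Put $s=t/k$. We first make one insertion. Fix $A,B\subset\Lambda$, and let $f$ be the probability that no space-time path inside $\Lambda$ joins $A\times\{0\}$ to $B\times\{s\}$. We claim that
$$P\big(A\times\{0\}\not\to(B+\zeta)\times\{s+L\}\big)\le\frac f{1-1/k}+\frac{4k^2}{N\eta}.\tag{4}$$

For $0\le i<N$, let $G_i$ be the indicator that some $a\in\Lambda$ satisfies both

- $A\times\{0\}\to(a,iL)$ inside $\Lambda$;
- $(a+\zeta,(i+1)L)\to(B+\zeta)\times\{s+L\}$ inside $\Lambda+\zeta$.

By independence and translation invariance, $EG_i=1-f$. When $G_i=1$, let $a_i$ be the first such $a$ in a fixed enumeration. Let $J_i$ be the indicator that $G_i=1$ and $(a_i,iL)\to(a_i+\zeta,(i+1)L)$. If some $J_i=1$, the required connection exists.

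Split the arrows in $(jL,(j+1)L]$ into those with both ends in $\Lambda$, called $\mathcal X_j$, and the rest, called $\mathcal Y_j$. All these families are independent. Since $\Lambda$ and $\Lambda+\zeta$ are disjoint, $G_i$ and $a_i$ depend only on $(\mathcal X_j)_{j<i}$ and $(\mathcal Y_j)_{j>i}$. The variable $J_i$ depends on these and on $\mathcal X_i,\mathcal Y_i$.

Let $J_i'$ be $J_i$ averaged over $\mathcal X_i$. Averaging $J_i'$ over $\mathcal Y_i$ gives $\eta G_i$. For $i<j$:

- $J_i-J_i'$ does not depend on $\mathcal X_j$, while $J_j-J_j'$ averages to zero over $\mathcal X_j$.
- $J_j'-\eta G_j$ does not depend on $\mathcal Y_i$, while $J_i'-\eta G_i$ averages to zero over $\mathcal Y_i$.

Thus each of the sequences $(J_i-J_i')$ and $(J_i'-\eta G_i)$ is orthogonal. This is a forward–backward martingale decomposition, in the spirit of Lyons and Zheng. Each term has second moment at most $EJ_i^2\le\eta$, so
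$$E\Big(\sum_i(J_i-\eta G_i)\Big)^2\le4N\eta .$$
If all $J_i$ vanish, then either $\sum_i(1-G_i)>N(1-1/k)$ or $|\sum_i(J_i-\eta G_i)|\ge\eta N/k$. Markov's and Chebyshev's inequalities give (4).

Now let $f_j$ be the probability that there is no space-time path from $(0,0)$ to $(x+j\zeta,t+jL)$ which lies in $\Lambda+j\zeta$ from time $j(s+L)$ onward. Then $f_0=P(T_\Lambda(0,x)>t)$, and $f_k$ is the probability to be bounded.

For $j<k$, apply (4) in $\Lambda+j\zeta$, starting at time $j(s+L)$. Take $A$ to be the sites of $\Lambda+j\zeta$ reached at that time. Take $B$ to be the sites from which the target is reached, inside $\Lambda+j\zeta$, during the last $(k-j-1)s$ units of time. The corresponding final set for $f_{j+1}$ has the law of $B+\zeta$. In both cases the initial set, the final set and the arrows in between are independent. Hence
$$f_{j+1}\le\frac{f_j}{1-1/k}+\frac{4k^2}{N\eta}.$$
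Iterate, using $(1-1/k)^{-k}\le4$. ∎

## 4. Proof of Theorem 1

**Proposition 7.** There are $A,R_0$ such that, for $R\ge R_0$, no $p_+,p_-\in S^*$ and $v,v_+,v_-\in S$ satisfy
$$p_\pm\cdot v\ge1-R^{-A},\qquad p_\pm\cdot v_\pm\ge1-R^{-A},\qquad\pm\, q\cdot v_\pm\ge R^{-1}\tag{5}$$
for both signs, where $q=(p_+-p_-)/2$.

*Proof.* Suppose that (5) holds with $A\ge15$ and $R$ large. We fix $A$ in Step 6; no earlier constant depends on it. Put
$$p=(p_++p_-)/2,\qquad W=R^{12},\qquad\ell=\log R.$$
For a path $\gamma$ with displacement $z$, define the *excesses*
$$H(\gamma)=\tau(\gamma)-p\cdot z,\qquad H_\pm(\gamma)=\tau(\gamma)-p_\pm\cdot z .$$
They are additive under concatenation, and
$$H=\min(H_+,H_-)+|q\cdot z|.\tag{6}$$

### Step 1. A shortcut across a slab

*There is $\zeta\in\mathbb Z^d$ with*
$$q\cdot\zeta>2W,\qquad\mu(\zeta)\le CR^{14},\qquad F_\zeta(p_+\cdot\zeta-1)\ge R^{-C}.\tag{7}$$

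Let $\Gamma$ be the number of lattice points in $2R^{14}S$, and put $\eta_0=(4\Gamma)^{-4}\ge R^{-C}$. Call a path with displacement $z$ and time $\tau$ *rare* if $F_z(\tau)<\eta_0$. Two given sites are joined by a rare path with probability at most $\eta_0$.

Take the geodesic from $0$ to $[nv_+]$, where $n\to\infty$ with $R$ fixed. Cut it into $k$ consecutive pieces. End a piece when the geodesic ends, or as soon as

1. it is rare, or
2. its displacement $z$ has $\mu(z)\ge R^{14}$, or
3. its displacement has $q\cdot z\ge3W$.

A piece with its last edge removed is not rare. By (3) and then (1), every piece therefore satisfies
$$F_z(\tau+1)\ge\eta_0/2,\qquad\tau\ge\mu(z)-R^{10}.\tag{8}$$

Every piece has $q\cdot z\le4W$, so $k\ge n/(5R^{13})$. Almost surely the total time is at most $(1+o(1))n$. Hence the total $H_+$ is at most $(R^{-15}+o(1))n\le k$. By (8), at most $3n/R^{14}\le15k/R$ pieces are of type 2. By Lemma 5, with pairs of endpoints as labels, fewer than $k/4$ are of type 1. So at least $k/2$ are of type 3.

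Fix such a realization. Let $-g$ be the smallest of $0$ and the values of $H_+$ on the pieces. The pieces of type 3 have total $H_+$ at most $k+gk/2$. One of them, with displacement $z_1$, therefore has $H_+\le2+g$.

Let $z_2$ be the displacement of a piece with $H_+=-g$, taking the trivial path if $g=0$. By (8),
$$p_+\cdot z_2\ge\mu(z_2)-R^{10}\ge p_-\cdot z_2-R^{10},$$
so $q\cdot z_2\ge-R^{10}$. Finally, choose a lattice vector $z_3$ with $\mu(z_3)\le C$ and $p_+\cdot z_3\ge6$. We have
$$F_{z_1}(p_+\cdot z_1+3+g)\ge\eta_0/2,\qquad F_{z_2}(p_+\cdot z_2+1-g)\ge\eta_0/2,\qquad F_{z_3}(p_+\cdot z_3-5)\ge c.$$
By (3), $\zeta=z_1+z_2+z_3$ satisfies (7).

### Step 2. Cheap displacements have polynomial length

A *$u$-link* from $x$ is a path starting at $x$ with $H\le u$, all of whose vertices $z$ satisfy $|q\cdot(z-x)|\le u$. A $u$-link followed by a $u'$-link is a $(u+u')$-link.

For $1\le u\le W$ put $\theta(u)=(u/R^{13})^{\ell^2}$. This function is superadditive, and $e^{-13\ell^3}\le\theta(u)\le e^{-\ell^3}$. For a constant $D\ge30$ chosen below, let
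$$K_u=\{x\in\mathbb Z^d:\ \mu(x)\le uR^D,\ \ P(\text{no $u$-link from $0$ to }x)\le\theta(u)\}.$$
These sets increase with $u$ and contain $0$. They satisfy $K_u+K_{u'}\subset K_{u+u'}$, and $|q\cdot x|\le u$ on $K_u$.

*For a suitable $D=D(d)$,*
$$K_W\subset R^DS.\tag{9}$$

Suppose that $x\in K_W$ and $n=\mu(x)>R^D$. Apply Lemma 6 with $\zeta$ from (7) and
$$\Lambda=\{z:|q\cdot z|\le W\},\quad L=p_+\cdot\zeta-1,\quad t=p\cdot x+W,\quad k=\lceil2W\rceil+1.$$
We have $P(T_\Lambda(0,x)>t)\le e^{-\ell^3}$. By (1) this forces $t\ge n/2$, so we may take $N\ge nR^{-27}$. Moreover,
$$t+kL\le p_+\cdot(x+k\zeta)-1\le\mu(x+k\zeta)-1,\qquad\mu(x+k\zeta)\le2n.$$
Lemma 6 and (2) give
$$\tfrac14(2n)^{-2/3}\le4e^{-\ell^3}+R^{C_1}/n,$$
where $C_1$ does not depend on $D$. With $D=3C_1+30$, this is false for $R^D<n\le WR^D$. This proves (9).

### Step 3. A doubling scale

By (9), $|K_W|\le R^\nu$, where $\nu=dD+1$. Choose $U\in[1,W]$ at which $|K_U|U^{-\nu}$ is within a factor 2 of its infimum. Then $U^{-\nu}\le2R^\nu W^{-\nu}$, so $U\ge R^{11}/2$. Also $|K_U|\le2(U/u)^\nu|K_u|$ for $1\le u\le U$. Set
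$$w=U/6\ge R^{10},\qquad\rho=w/\ell^6,\qquad V_j=K_{jw}-K_{jw}\quad(1\le j\le5).$$
The difference sets $V_j$ are symmetric, and $V_i+V_j\subset V_{i+j}$. On $V_j$ we have $\mu\le2R^D$ and $|q\cdot z|\le2jw$. The set $V_1$ contains the unit lattice vectors.

Ruzsa's triangle inequality gives $|V_5|\,|K_w|\le|K_{6w}|^2$. Indeed, fix one representation $a-b$ of each element of $V_5$. Then $(a-b,z)\mapsto(a+z,b+z)$ is injective on $V_5\times K_w$. Consequently
$$|V_5|\le C(w/u)^\nu|K_u|\qquad(1\le u\le w).\tag{10}$$

Let $\mathcal G_u$ be the event that for all $x\in V_5$ and $\xi\in K_u$ there is a $u$-link from $x$ to $x+\xi$. A union bound gives $P(\mathcal G_u^c)\le R^C\theta(u)$.

### Step 4. Gains are unlikely

*Let $\mathcal A$ be the event that some path in $V_3$ has $\min(H_+,H_-)\le-\rho$. Then $P(\mathcal A)\le1/\ell$.*

We treat $H_+$; the argument for $H_-$ uses $v_-$. We first show that, for each $x$ with $\mu(x)\le4R^D$,
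$$P\big(\text{some path from $0$ to $x$ in }\{|q\cdot z|\le20w\}\text{ has }H_+\le-\rho/2\big)\le R^{-1/2}.\tag{11}$$

Suppose not. Put $M=\lceil R\rceil$ and $h_j=[50jw\,v_+/(q\cdot v_+)]$ for $0\le j\le M$. The translates of the event by the $h_j$ involve disjoint slabs. So one of them occurs with probability at least $1-e^{-\sqrt R}$.

Each vector $h=h_j$ or $h=h_M-h_j$ satisfies $\mu(h)\le100wR^2$, and $\mu(h)-p_+\cdot h\le C$ by (5). By (1), with probability at least $1-e^{-R}$, all the geodesics from $0$ to $h_j$ and from $x+h_j$ to $x+h_M$ have
$$H_+\le C(wR^2)^{2/3}\le Cw^{4/5}=o(\rho).$$
Concatenation gives $T(0,x+h_M)\le\mu(x+h_M)-1$ with probability at least $1-2e^{-\sqrt R}$. This contradicts (2), and proves (11).

Now suppose that $\mathcal G_{\rho/10}$ holds and that a path in $V_3$ from $x$ to $y$ has $H_+\le-\rho$. For any $\xi,\xi'\in K_{\rho/10}$, extend it by two links to a path from $x-\xi$ to $y+\xi'$. Each link has $H_+\le\rho/5$, and the extended path stays in $\{|q\cdot z|\le7w\}$. So a translate of the event in (11) occurs for at least $|K_{\rho/10}|^2$ pairs of endpoints in $V_4$. Taking expectations and using (10),
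$$P(\mathcal A)\le P(\mathcal G_{\rho/10}^c)+2R^{-1/2}\frac{|V_4|^2}{|K_{\rho/10}|^2}\le R^Ce^{-\ell^3}+CR^{-1/2}\ell^{12\nu}\le1/\ell .$$

### Step 5. Thin cheap crossings are unlikely

*For $a\in\mathbb R$, let $\mathcal B_a$ be the event that some path in $V_3\cap\{|q\cdot z-a|\le11\rho\}$ has $H\le6\rho$ and displacement outside $V_1$. Then $P(\mathcal B_a)\le1/\ell$.*

Let $h=[25\rho\,v_+/(q\cdot v_+)]$. We first check that $h\in K_{26\rho}$. By (5), both $q\cdot h$ and $\mu(h)-p\cdot h$ equal $25\rho+O(1)$. Put $r=26\rho R\ge\mu(h)$, and note that $r^{2/3}=o(\rho)$.

By (1), except with probability at most $\theta(1)$, we have $|T(x,y)-\mu(y-x)|\le r^{2/3}$ for all sites $x,y\in3rS$. The geodesic from $0$ to $h$ then stays in $2rS$ and has $H\le26\rho$. Since $\mu(z)\ge p\cdot z+|q\cdot z|$, each of its vertices satisfies
$$|q\cdot z|\le\mu(z)+\mu(h-z)-p\cdot h\le\mu(h)-p\cdot h+3r^{2/3}\le26\rho .$$
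So $h\in K_{26\rho}$. With $M=\lceil\ell^5\rceil$, it follows that $mh\in K_{w/8}$ for $0\le m\le M$.

Suppose that $P(\mathcal B_a)>1/\ell$. For $b,b'\in V_4$, let $\mathcal F(b,b')$ be the event that $\mathcal B_a$ has a witness from $b+K_{w/8}$ to $b'-K_{w/8}$. On $\mathcal B_a$, at least $|K_{w/8}|^2$ of these events occur. By (10), some fixed pair has $P(\mathcal F(b,b'))\ge c/\ell$.

The translates of this event by $mh$, $0\le m\le M$, involve disjoint slabs. They all fail with probability at most $e^{-c\ell^4}$. If the $m$th translate and $\mathcal G_{w/8}$ both occur, we can travel
$$b\ \to\ b+mh\ \to\ \text{(the witness)}\ \to\ b'+mh\ \to\ b'+Mh .$$
The four connections are $(w/8)$-links and the witness is a $22\rho$-link. The whole path is therefore a $w$-link. The construction fails with probability at most
$$e^{-c\ell^4}+R^C8^{-\ell^2}\theta(w)\le\theta(w).$$
Also $\mu(b'-b+Mh)\le5R^D\le wR^D$. Hence $b'-b+Mh\in K_w$.

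But any witness of $\mathcal F(b,b')$ has displacement
$$(b'-b+Mh)-(\xi+\xi'+Mh)\qquad\text{with }\xi,\xi'\in K_{w/8}.$$
This lies in $K_w-K_w=V_1$, contrary to the definition of a witness.

### Step 6. The contradiction

Fix $A=D+1$. Choose a maximal set $\mathcal N\ni0$ of sites such that the sets $b+K_w$, $b\in\mathcal N$, are disjoint. By maximality, we can assign to each site $x$ some $b(x)\in\mathcal N$ with $x\in b(x)+V_1$, and $b(0)=0$.

Cut the geodesic from $0$ to $[nv]$ into pieces $\gamma_1,\dots,\gamma_k$. End a piece as soon as its displacement leaves $V_1$, or one of its subpaths has $\min(H_+,H_-)\le-\rho$, or the geodesic ends. Let $x_i$ be the start of $\gamma_i$, and put
$$b_i=b(x_i),\qquad j_i=\lfloor q\cdot x_i/\rho\rfloor .$$
Then $\gamma_i\subset x_i+V_2\subset b_i+V_3$.

Each displacement has norm at most $2R^D$, so $k\ge n/(3R^D)$. By (5), almost surely for large $n$,
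$$\sum_iH(\gamma_i)\le(R^{-A}+o(1))n\le k.$$

One edge lowers an excess by at most $C$. So every subpath of a piece has $H_\pm\ge-2\rho$. Split $\gamma_i$ at any vertex $z$ and apply (6) to both parts. This gives
$$m_i:=H(\gamma_i)+4\rho\ \ge\ \max_{z\in\gamma_i}|q\cdot(z-x_i)|\ \ge\ 0,\qquad\sum_im_i\le5\rho k.\tag{12}$$

We count the possible label sequences $(b_i,j_i)_{i\le k}$. The first label is $(0,0)$. Since $b_{i+1}+K_w\subset b_i+V_5$, there are at most $|V_5|/|K_w|\le C$ choices of $b_{i+1}$ given $b_i$. By (12), $\sum_i|j_{i+1}-j_i|\le6k$, which leaves at most $2^k\binom{7k}k$ sequences $(j_i)$. So there are at most $\Gamma_0^k$ label sequences, with $\Gamma_0$ depending only on $d$.

By (12), at least $k/2$ pieces have $m_i\le10\rho$. Each of these, apart from the last piece, contains a witness for the translate by $b_i$ of
$$\mathcal A\cup\mathcal B_{j_i\rho-q\cdot b_i}.$$
By Steps 4 and 5, this event has probability at most $2/\ell$, which is below $(4\Gamma_0)^{-4}$ for large $R$. The pieces are edge-disjoint, and $k\to\infty$ with $n$. This contradicts Lemma 5. ∎

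### Deduction of Theorem 1

Take $x,y,z\in\partial S$ and put $\varepsilon=\Delta(x,y)+\Delta(y,z)$. Choose $p_\pm\in S^*$ with $p_+\cdot(x+y)=\mu(x+y)$ and $p_-\cdot(y+z)=\mu(y+z)$. Then $p_+\cdot x$, $p_\pm\cdot y$ and $p_-\cdot z$ are all at least $1-\varepsilon$. Also
$$p_-\cdot x\le\mu(x+z)-p_-\cdot z\le1-\Delta(x,z)+\varepsilon.$$
So $2q\cdot x\ge\Delta(x,z)-2\varepsilon$, and the same bound holds for $-2q\cdot z$.

Apply Proposition 7 with $(v_+,v,v_-)=(x,y,z)$. It gives $\Delta(x,z)\le2\varepsilon+2/R$ whenever $R\ge R_0$ and $\varepsilon\le R^{-A}$. Since $\Delta\le2$, the inequality of Theorem 1 follows with $\alpha=1/A$.

Thus $\Delta=0$ is an equivalence relation on $\partial S$. Its classes are closed and convex, and every convex subset of $\partial S$ lies in one class. The classes are therefore the maximal faces.

There are at least two classes, since $\Delta(x,-x)=2$. By Sierpiński's theorem, a compact connected metric space has no nontrivial partition into countably many closed sets. So there are uncountably many classes. By separation and maximality, each is the intersection of $S$ with a supporting hyperplane, and so contains an extreme point of $S$. ∎

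## 5. Straightness and Theorem 2

The next lemma replaces uniform curvature. Each use of Theorem 1 loses a power $\alpha$, and doubly exponential scales make up for the loss.

**Lemma 8.** There is $\beta=\beta(d)>0$ with the following property. Fix $\kappa$, and let $a$ be large in terms of $\kappa$. Suppose that $X:[a,b]\to\mathbb R^d$ satisfies
$$|\mu(X_s)-s|\le\kappa s^{2/3},\qquad\mu(X_t-X_s)\le t-s+\kappa t^{2/3}\qquad(a\le s\le t\le b).$$
Then $\Delta(X_s,X_t)\le s^{-\beta}$ for all $a\le s\le t\le b$.

*Proof.* Choose $p\in S^*$ with $p\cdot X_t=\mu(X_t)$. Then $p\cdot X_s\ge s-2\kappa t^{2/3}$. So for $t\le s^{5/4}$,
$$\Delta(X_s,X_t)\le1-p\cdot\hat X_s\le3\kappa t^{2/3}/\mu(X_s)\le s^{-1/7}.$$

Fix $j$ with $\lambda=(5/4)^j\ge2/\alpha$. Applying Theorem 1 $j-1$ times gives $\gamma=\gamma(d)>0$ such that $\Delta(X_s,X_t)\le s^{-\gamma}$ for $t\le s^\lambda$.

Put $\beta=\alpha\gamma/2$. We prove the claim for $t\le s^{\lambda^m}$ by induction on $m$, simultaneously for all $s$. The case $t\le s^\lambda$ is done. Otherwise use the intermediate time $s^\lambda$. Since $\lambda\beta\ge\gamma$,
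$$\Delta(X_s,X_t)\le C(s^{-\gamma}+s^{-\lambda\beta})^\alpha\le2Cs^{-\alpha\gamma}\le s^{-\beta}.\qquad∎$$

*Proof of Theorem 2.* By (1) and Borel–Cantelli, almost surely for all large $r$ we have $|T(x,y)-\mu(y-x)|\le2r^{2/3}$ for all sites $x,y\in3rS$.

On any geodesic from $0$, let $X_s$ be the last vertex reached by time $s$, for $s$ up to its total time. For large $s$ we have $X_s\in2sS$, and $s-T(0,X_s)\le3s^{2/3}$ by the bound for the next edge. So Lemma 8 applies with $\kappa=5$, beyond a random time common to all these geodesics.

Any two limiting directions of a ray therefore have $\Delta=0$. Given $u\in\partial S$, a subsequential limit of the geodesics from $0$ to $[nu]$ is a ray with $\Delta(X_s,u)\le s^{-\beta}$ for large $s$. Its limiting directions lie in the maximal face of $u$. ∎

## 6. Lineages and Theorem 3

Construct the competition model from the arrows: an arrow from an occupied site copies its colour to the target.

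The *lineage* of an occupied point $(x,t)$ is traced backward in time, crossing every incoming arrow that comes from an occupied site. Colour is constant along a lineage. A *voter path* is traced backward crossing *every* incoming arrow. Run backward from a fixed point, it is a simple random walk.

There is a constant $\kappa$ such that, almost surely, the following hold for all $t$ beyond a random time $s_0$.

- **(L1)** $(t-\kappa t^{2/3})S\cap\mathbb Z^d\subset Z(t)\subset(t+\kappa t^{2/3})S$.
- **(L2)** Every space-time path on $[s,s']\subset[0,t]$ starting in $2tS$ has $\mu(X_{s'}-X_s)\le s'-s+\kappa t^{2/3}$.
- **(L3)** Every voter path on $[s,s']\subset[0,t]$ staying in $2tS$ has $\mu(X_{s'}-X_s)\le\kappa t^{2/3}$.

At integer times these follow from (1), the random walk tail bound $C\exp(-ct^{1/3})$, a union bound and Borel–Cantelli. For the outer bounds, apply (1) to the first site outside the ball in question. For real times, use monotonicity in (L1), let paths wait in (L2), and use (L2) on the two fractional end intervals in (L3).

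**Lemma 9.** Almost surely there is $s_1$ such that the following holds for all large $t$. If $x\in Z(t)$ and $\mu(x)\ge t^{3/4}$, then the lineage $X$ of $(x,t)$ has a time $\sigma\le t$ with
$$\mu(X_\sigma-x)+|\sigma-\mu(x)|\le Ct^{2/3},$$
and for all $s\in[s_1,\sigma]$,
$$|\mu(X_s)-s|\le Cs^{2/3},\qquad\Delta(X_s,x)\le s^{-\beta}+Ct^{-1/12}.$$

*Proof.* Enlarge $s_0$ if necessary. Call $s\in[s_0,t]$ a *front time* if $\mu(X_s)\ge s-2\kappa s^{2/3}$. At other times in $[s_0,t]$, all neighbours of $X_s$ are occupied by (L1). So $X$ is a voter path on intervals without front times.

Front times exist, since otherwise (L3) gives $\mu(x)\le2s_0+\kappa t^{2/3}$. Let $\sigma$ be their supremum. Then (L1) and (L3) give the first assertion.

For $s\in[s_0,\sigma]$, let $s'$ be the first time at or after $s$ in the closure of the set of front times. Apply (L3) with $s'$ in place of $t$. Allowing for one jump at $s'$, we get
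$$\mu(X_s)\ge s'-4\kappa(s')^{2/3}\ge s-4\kappa s^{2/3}.$$
With (L1) and (L2), this verifies the hypotheses of Lemma 8 on $[s_1,\sigma]$, for $s_1$ large. So $\Delta(X_s,X_\sigma)\le s^{-\beta}$. Finally, $\mu(\hat X_\sigma-\hat x)\le Ct^{-1/12}$. ∎

*Proof of Theorem 3.* Choose $u_1,\dots,u_k$ in distinct maximal faces. By Theorem 1, there is $r\in(0,1/10)$ such that the sets $\{y:\Delta(y,u_i)\le5r\}$ are disjoint. Let $\mathcal C_i=\{x\ne0:\mu(\hat x-u_i)<r\}$. For large $s$, let $Q_i(s)$ be the connected component of $[su_i/2]$ in
$$\{y\in Z(s):\ \mu(y)\ge s/4,\ \Delta(y,u_i)\le5r\}.$$
These sets are disjoint, and they are determined by $s$ and $Z(s)$.

We claim that almost surely every large $s$ has this property:

> $(*)$ For all sufficiently large $t$ and all $i$, the lineage of each $x\in Z(t)\cap\mathcal C_i$ with $\mu(x)\ge t^{3/4}$ lies in $Q_i(s)$ at time $s$.

By Lemma 9, during $[s/2,s]$ such a lineage has $\mu\ge s/4$ and $\Delta(\cdot,u_i)<2r$. It therefore suffices to connect $y=X_{s/2}$ to $[su_i/2]$.

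Choose $p\in S^*$ with $p\cdot\hat y>1-2r$ and $p\cdot u_i>1-2r$. Every $z$ on the segment from $y$ to $su_i/2$ then has $p\cdot\hat z\ge1-2r$, hence $\Delta(z,u_i)\le4r$. Since $\mu(y)=s/2+o(s)$, it also has $s/3\le\mu(z)\le2s/3$. By (L1), a lattice path following this segment gives the connection. This proves $(*)$.

The set $Z(s)$ is connected for large $s$, because it contains a box around $Z(0)$. So there are a deterministic integer $s$ and a finite connected set $Z\supset Z(0)$ such that, with positive probability, $Z(s)=Z$ and $(*)$ holds. Given $Z(s)=Z$, the sets $Q_i=Q_i(s)$ are fixed, and $(*)$ depends only on arrows after time $s$.

It remains to reach $Z$ at time $s$, with positive probability, in such a way that the $Q_i$ are monochromatic and have distinct colours. It is enough to give a finite sequence of births that does this.

First fill $Z$ by births into empty sites. Put a token on one site of each colour. Moving a token by a birth to a token-free neighbour keeps the token sites differently coloured. Indistinguishable tokens on a finite connected graph can be moved to any prescribed set of $k$ sites, so we can place one in each $Q_i$. Finally, spread the colour of each token through its connected set $Q_i$.

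The Markov property now gives the theorem, after relabelling the cones. The claim about positive fractions follows from (L1). ∎

## 7. Proof of Theorem 4

Let $d=2$ and call the given colour red. The remaining difficulty is that voter dynamics might erase a thin red trail behind the front.

Let $f_r(A)$ be the probability that the voter model started from a finite set $A$ is extinct by time $r$, and put $\pi_r=1-f_r(\{0\})$. Bramson and Griffeath [BG] proved that $\pi_r\ge c(\log r)/r$ for large $r$. We also use the following negative correlation, which goes back to Arratia [Ar]:
$$f_r(A\cup\{x\})\le(1-\pi_r)f_r(A)\qquad(x\notin A).\tag{13}$$

To see (13), give opinion $-1$ to $A$, opinion $+1$ to $x$, and opinion $0$ to all other sites. In a finite box the dynamics is monotone and jumps only between comparable states. By Harris's theorem [Ha], its law at time $r$ has positive correlations. Extinction of $-1$ is an increasing event and extinction of $+1$ is a decreasing event. Letting the box grow gives (13).

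**Lemma 10.** Fix a ball $B\subset\mathbb R^2$ and $\delta>0$. Almost surely the following holds for all large $n=2^j$. Suppose that a red lineage $X$ stays in $nB$ during $[s,s']\subset[0,n]$, where $s,s'$ are integers, and that $\mu(X_{s'}-X_s)\ge\delta n$. Then at every time in $[s',n]$ there is a red site within $\mu$-distance $\kappa n^{2/3}$ of $nB$.

*Proof.* Call an interval $[m,m+1]$, with $m$ an integer, a *break* of a space-time path if the path is not a voter path on it. We first show that $X$ has many breaks.

For a unit lattice vector $\mathbf e$ and $0<\lambda\le1$,
$$\sum_yP\big((0,0)\to(y,1)\text{ by a voter path}\big)e^{\lambda\mathbf e\cdot y}=e^{2(\cosh\lambda-1)}\le e^{2\lambda^2}.$$
The same sum for arbitrary space-time paths is at most $C$, since the expected number of such paths with $m$ jumps is $4^m/m!$.

Consider the event that some path starts in $nB$, moves distance at least $\delta n$ between two integer times in $[0,n]$, and has at most $\delta'n$ breaks. By independence of the unit intervals, its probability is at most
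$$C_Bn^4\sum_{i\le\delta'n}\binom niC^i\exp(2\lambda^2n-c\lambda\delta n).$$
Choose $\lambda$ small, and then $\delta'$ small. The bound becomes exponentially small in $n$. So we may assume that $X$ has more than $\delta'n$ breaks in $[s,s']$.

For fixed $n$, define a set $M_t$ of *marked* sites, initially empty. At each integer time in $[0,n]$, mark all red sites in $nB$. Between integer times, every arrow copies the status of its source, marked or unmarked, to its target. Marked sites are always red. Let $I_t$ be the total number of new marks added at integer times up to $t$.

If $X_{m+1}$ is marked just before time $m+1$, then its voter path on $[m,m+1]$ is marked throughout. This path is then occupied, and so equals the lineage. Each break in $[s,s']$ therefore produces a new mark, and $I_{s'}\ge\delta'n$.

The process
$$f_{n-t}(M_t)\,(1-\pi_n)^{-I_t},\qquad0\le t\le n,$$
is a martingale between integer times. By (13), it does not increase when marks are added. It is thus a nonnegative supermartingale with initial value at most 1. The maximal inequality gives
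$$P\big(M_t=\emptyset\text{ and }I_t\ge\delta'n\text{ for some }t\le n\big)\le e^{-\delta'n\pi_n}\le n^{-c\delta'}.$$
This is summable over $n=2^j$. So for large $j$, the set $M_t$ is nonempty throughout $[s',n]$. Every marked site is joined to $nB$ by an occupied voter path, and (L3) completes the proof. ∎

*Proof of Theorem 4.* Suppose that red survives. Let $\Theta$ be the set of $u\in\partial S$ that are limits of $x_m/t_m$, with $t_m\to\infty$ and $x_m\in\mathcal R(t_m)$. This set is closed.

Suppose that $x_m\in\mathcal R(t_m)$, $t_m\to\infty$ and $x_m/t_m\to z\neq0$. Then $z\in S$. Lemma 9 gives times $\sigma_m\to\infty$ and sites $y_m\in\mathcal R(\sigma_m)$ with $y_m/\sigma_m\to\hat z$. Hence $\hat z\in\Theta$. So all limit points of $\mathcal R(t)/t$ lie in the stated set. If $\Theta$ is empty, this already proves convergence to $\{0\}$.

Conversely, let $u\in\Theta$ and $0<a<a+\varepsilon<1$. By strict convexity and compactness, $\Delta(y,u)\to0$ forces $\hat y\to u$. Given a large $t$, apply Lemma 9 to a sufficiently late term of a sequence defining $u$. We obtain a red lineage with $X_s=su+o(t)$, uniformly for $\lfloor at\rfloor\le s\le\lfloor(a+\varepsilon)t\rfloor$.

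Let $n\in[t,2t)$ be a power of two. On this time interval the lineage stays within $2\varepsilon n$ of $atu$, and it moves at least $\varepsilon n/4$. Fix finitely many $\mu$-balls of radius $3\varepsilon$ such that every ball of radius $2\varepsilon$ centred in $S$ lies in one of them. Lemma 10, applied to these balls with $\delta=\varepsilon/4$, gives a red site at time $t$ within $13\varepsilon t$ of $atu$.

Letting $\varepsilon\to0$ through rational values shows that the distance from $au$ to $\mathcal R(t)/t$ tends to zero. By approximation this also holds for $a=0$ and $a=1$. Compactness now gives Hausdorff convergence. The limits cover $S$ by (L1). ∎

## References

- [AD] A. Auffinger, M. Damron, *Differentiability at the edge of the percolation cone and related results in first-passage percolation*, arXiv:1105.4172.
- [ADH] A. Auffinger, M. Damron, J. Hanson, *50 years of first passage percolation*, arXiv:1511.03262.
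- [AGH] R. Arratia, S. Garibaldi, A. Hales, *The van den Berg–Kesten–Reimer operator and inequality for infinite spaces*, Bernoulli 24 (2018).
- [Al] K. Alexander, *Approximation of subadditive functions and convergence rates in limiting-shape results*, Ann. Probab. 25 (1997).
- [Ar] R. Arratia, *Limiting point processes for rescalings of coalescing and annihilating random walks on $\mathbb Z^d$*, Ann. Probab. 9 (1981).
- [AT] A. Auffinger, S. Tang, *On the time constant of high dimensional first passage percolation*, arXiv:1601.07898.
- [BG] M. Bramson, D. Griffeath, *Asymptotics for interacting particle systems on $\mathbb Z^d$*, Z. Wahrsch. Verw. Gebiete 53 (1980).
- [BK] J. van den Berg, H. Kesten, *Inequalities with applications to percolation and reliability*, J. Appl. Probab. 22 (1985).
- [CL] C. Coletti, L. de Lima, *Coexistence of species in a competition model on random geometric graphs*, arXiv:2501.10611.
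- [DH] M. Damron, M. Hochman, *Examples of nonpolygonal limit shapes in i.i.d. first-passage percolation and infinite coexistence in spatial growth models*, arXiv:1009.2523.
- [GM] O. Garet, R. Marchand, *Coexistence in two-type first-passage percolation models*, Ann. Appl. Probab. 15 (2005).
- [H1] C. Hoffman, *Coexistence for Richardson type competing spatial growth models*, Ann. Appl. Probab. 15 (2005).
- [H2] C. Hoffman, *Geodesics in first passage percolation*, Ann. Appl. Probab. 18 (2008).
- [Ha] T. Harris, *A correlation inequality for Markov processes in partially ordered state spaces*, Ann. Probab. 5 (1977).
- [HP] O. Häggström, R. Pemantle, *First passage percolation and a model for competing spatial growth*, J. Appl. Probab. 35 (1998).
- [JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *Geodesics with a common direction in the planar corner growth model*, arXiv:2612.13572.
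- [K] H. Kesten, *On the speed of convergence in first-passage percolation*, Ann. Appl. Probab. 3 (1993).
- [KL] G. Kordzakhia, S. Lalley, *A two-species competition model on $\mathbb Z^d$*, arXiv:math/0512550.
- [N] C. Newman, *A surface view of first-passage percolation*, Proc. ICM Zürich 1994.
- [O] OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, preprint dated 24 September 2026, github.com/openai/math.
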